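\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title{Critically pinned capillary interfaces in a two-dimensional porous medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a liquid that slowly invades a planar porous medium formed by thin grains placed at the points of a Poisson process. Simulations going back to Cieplak and Robbins suggested that a sufficiently wetting liquid floods a porous medium compactly, behind a self-affine front. Grassberger conjectured instead that in isotropic planar media the transition is always of percolation type. We prove that for thin grains there is no compact phase, whatever the contact angle. There is a single critical pressure. At this pressure the equilibrium interfaces have the box-crossing property and are fractal. The saturation is a continuous function of the pressure, and it vanishes at the critical pressure between two powers. In a large container under weak gravity we identify the limiting saturation profile, show that no Haines jump has macroscopic volume, and bound the width of the front between two powers of the Bond number. The main tool is a Russo--Seymour--Welsh theory for oriented curves that can be joined freely only by left turns.
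\end{abstract}

\section{Introduction}

In this paper we study how a liquid enters a two-dimensional random porous medium when its pressure is raised slowly. The interface between liquid and air is a chain of menisci attached to the grains. It adjusts smoothly until it loses its hold somewhere, and then it jumps to another equilibrium. These are the Haines jumps \cite{Haines}, observed for instance in \cite{Maloy}. We ask at what pressure the liquid goes through, what the pinned interface looks like at that pressure, and whether a single jump can fill a positive fraction of the medium.

Calle, Cuesta and Vel\'azquez \cite{CCV} formulated the equilibrium problem for randomly placed circular grains, as a step towards a theory of these jumps. When capillarity dominates, they showed by comparison with site percolation at high density that equilibria can follow any prescribed curve in a suitable horizontal band. This is a situation of strong pinning. It does not reach the threshold at which the interface lets go and the large jumps take place.

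The behaviour at that threshold has long been debated. The simulations of Cieplak, Robbins and Martys \cite{CR,MCR} indicate a critical contact angle. Above it, the invaded region is fractal, as in percolation. Below it, neighbouring menisci cooperate, the front is self-affine and the liquid floods the medium uniformly. Drossel and Dahmen \cite{DD} argued against the analogous phase in the random-field Ising model. Grassberger \cite{Grassberger} conjectured that critically pinned interfaces in isotropic planar media with short-range disorder always belong to the percolation class, so that the apparent compact phase is a finite-size effect.

The mathematical work on such interfaces concerns the two sides of the threshold. Pinning at small force was proved in \cite{DDS}. The order of magnitude of the threshold for sparse obstacles was found in \cite{CDO}. Criteria for ballistic motion are given in \cite{BT,FI2}, and homogenization in the moving phase is proved in \cite{FI1}. Capillary hysteresis has been derived for simplified pore geometries in \cite{Schweizer}. We know of no earlier theorem that decides between the two scenarios at the threshold itself for a curvature-driven interface with overhangs.

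We decide it here for thin grains: the percolation scenario holds for every contact angle. The next subsection describes the model and the results, and ends with an outline of the paper.

\subsection{The mathematical model and main results}

The grains are the points of a Poisson process $\omega\subset\R^2$ of intensity $\nu$. In all the theorems the unit of length is chosen so that $\nu=1$. We write $x=(x_1,x_2)$, we let $D_r(x)$ be the open disc of radius $r$ about $x$, and $D_r=D_r(0)$.

A \emph{curve} is an oriented simple arc or simple closed curve made of finitely many regular arcs, each real-analytic on a closed parameter interval. The liquid lies on its left. We denote by $H$ the signed curvature, which is positive when the curve turns left. At a point other than an endpoint, $\Theta\in[0,2\pi]$ is the opening of the sector on the left, so $\Theta=\pi$ at smooth points. Between grains, an interface at rest solves the capillary equation
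\begin{equation}\label{capillary}
H=P(x),\qquad P(x)=p-Bx_2 .
\end{equation}
Here $B\ge0$ is the Bond number and $p$ is the excess pressure of the liquid at height zero.

Let $\vartheta\in(0,\pi)$ be the contact angle, measured through the liquid. Suppose that the liquid wets an arc of angle $\varphi\in(0,2\pi)$ on a circular grain. By Young's law, the two menisci leave the grain in directions that enclose the angle $\varphi+2\vartheta-\pi$. For a grain of negligible radius, Young's law therefore takes the form
\begin{equation}\label{young}
2\vartheta-\pi\le\Theta\le 2\vartheta+\pi .
\end{equation}
An \emph{equilibrium interface} is a curve that solves \eqref{capillary} and whose corners are at grains and satisfy \eqref{young}. This is the thin-grain version of the model of \cite{CCV}. For $B=0$ it is also the Foreman--Makin model of a line pinned by point obstacles \cite{FM}.

As is customary in pinning problems \cite{DDS}, the curves that stop the liquid are the stationary supersolutions.

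\begin{defin}
A \emph{barrier} is a curve such that $H\ge P$ on each of its arcs, $\Theta\le\pi$ away from the grains, and $\Theta\le\pi+2\vartheta$ at the grains. Nothing is required of $\Theta$ at the endpoints. A \emph{pocket} is a compact set whose boundary is a closed barrier oriented clockwise, so that the air is inside.
\end{defin}

Every equilibrium interface is a barrier. Conversely, at constant positive pressure every pocket lies inside a pocket bounded by an equilibrium interface (Lemma~\ref{equilibrium}). We assume that the air can escape, so the liquid occupies everything that no barrier shields. For $B=0$ and liquid supplied from infinity, the \emph{saturation} is thus
\[
S(p)=\Prob(\mbox{the origin lies in no pocket}).
\]
In a compact phase, $S$ would jump at the threshold.

We prove that for every $\vartheta\in(0,\pi)$ there is a critical pressure $p_c=p_c(\vartheta)\in(0,\infty)$, and we describe three regimes.

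\begin{enumerate}
\item {\bf The regime $B=0$, $p=p_c$ (Section~\ref{sec:critical}, Theorem~\ref{thm:critical}).} The probability that an equilibrium interface crosses a rectangle of given shape stays away from $0$ and from $1$ at all large scales. Closed equilibrium interfaces surround the origin at all scales with probability bounded below. With high probability, every interface of diameter $L$ near the origin has length at least $cL^{1+\kappa}$, where $\kappa>0$. Thus critically pinned interfaces are fractal.

\item {\bf The regime $B=0$, $p\ne p_c$ (Section~\ref{sec:off}, Theorems~\ref{thm:off} and \ref{thm:sat}).} Above $p_c$ long barriers are exponentially unlikely, and below $p_c$ their absence is exponentially unlikely. The correlation length is at most a power of $|p-p_c|^{-1}$. The saturation is continuous, it vanishes for $p\le p_c$, and
\[
c(p-p_c)^{\beta}\le S(p)\le C(p-p_c)^{\alpha}\qquad\mbox{for } p_c<p<p_c+1,
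\]
with positive exponents $\alpha,\beta$. Thus there is no compact phase.

\item {\bf The regime $L=O(1/B)$, $L\to\infty$ (Section~\ref{sec:gravity}, Theorem~\ref{thm:gravity}).} In a container of side $L$ filled from below, the saturation converges to the continuous profile $S(p-Bx_2)$. All Haines jumps have volume $o(L^2)$, even when $B=0$. Under gravity the front sits at height $(p-p_c)/B$, and its width lies between $cB^{-1/2}$ and $CB^{-1+\kappa}$.
\end{enumerate}

We do not identify the exponents, so we do not prove the part of Grassberger's conjecture that equates them with those of percolation. In particular we do not obtain the width $B^{-4/7}$, which is predicted in \cite{Wilkinson} and known for gradient percolation on the triangular lattice \cite{Nolin}. Nor do we treat grains of positive radius, as used in \cite{CR}: such a grain can pull the interface forward, and this destroys the monotonicity that we use.

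The difficulty is that the advance of the liquid is not a connectivity event, and that barriers are one-sided. Where two barriers cross, one can pass from one to the other by a left turn, but not by a right turn. The compact scenario is the one in which long barriers exist but fail to turn right and enclose air. Moreover, a reflection reverses the orientation of a barrier. Hence the Russo--Seymour--Welsh arguments \cite{Russo,SW,KST} do not apply as they stand. We show that a right turn costs only a constant factor (Lemma~\ref{gluing}), and we replace reflections by an average over rigid motions (Lemma~\ref{thin}).

Several ideas are borrowed. Conditioning on an extremal crossing comes from \cite{Russo,SW}. Gluing by a local modification with few preimages was developed for percolation on slabs in \cite{DST,NTW}. The use of decision trees away from the threshold follows \cite{DRT}, and the passage from crossing bounds to fractality adapts the straight-run argument of \cite{AB}.

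Section~\ref{sec:prelim} contains the deterministic facts about barriers. Section~\ref{sec:prob} develops the crossing estimates and then treats the three regimes in turn. Appendix~\ref{app} gives the proof of Lemma~\ref{equilibrium}.

\section{Preliminary Analysis: Gluing of Barriers}\label{sec:prelim}

In this section $\omega$ is any locally finite set. A sub-arc of a barrier is a barrier. Adding grains or lowering $P$ preserves barriers. Whether a curve is a barrier depends only on the grains that lie on it, its endpoints excepted. By analyticity, a finite union of curves is a finite plane graph.

A \emph{region} is a compact set bounded by a closed curve, which we orient clockwise. A boundary point is \emph{good} if the boundary is a barrier near it. The \emph{filled union} of finitely many regions is their union together with the bounded components of its complement.

\begin{lem}[Unions]\label{union}
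Let $K_1,\dots,K_n$ be regions whose interiors have connected union. Then their filled union $K$ is a region. A point of $\partial K$ is good if it is good for every $K_i$ that contains it. In particular, if all the $K_i$ are pockets, so is $K$.
\end{lem}

\begin{proof}
Suppose that the boundary walk of the exterior of $K$ visits a vertex twice. Then some closed loop through this vertex, otherwise outside $K$, has interior points of the $K_i$ on both sides. The vertex is interior to no $K_i$, so this contradicts connectedness. Hence $\partial K$ is simple. Each edge of $\partial K$ is an edge of some $\partial K_i$, with the same orientation. At a point $x\in\partial K$, the exterior sector of $K$ is contained in that of any $K_i\ni x$. The conditions on $H$ and $\Theta$ follow.
\end{proof}

\begin{lem}[Junctions]\label{junction}
Let $T$ be a pocket and let $\gamma,\tau$ be disjoint barriers. Suppose that $\gamma$ meets $T$ only at its final point and $\tau$ meets $T$ only at its initial point. Then $\gamma$, followed by the clockwise arc of $\partial T$ between these points, followed by $\tau$, is a barrier.
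\end{lem}

\begin{proof}
The curve is simple. At each of the two new corners, the sector on its left is part of the exterior sector of $T$.
\end{proof}

\begin{defin}\label{def:crossing}
Let $Q$ be a closed rectangle, let $A,A'$ be disjoint closed arcs of $\partial Q$, and let $U\subset\operatorname{int}Q\cup A\cup A'$. A \emph{crossing} is a barrier in $U$ that goes from $A$ to $A'$ and meets $\partial Q$ only at its endpoints. We denote by $W(\gamma)$ the closed part of $Q$ on the left of a crossing $\gamma$, and we set
\[
W=W(\omega)=\bigcap_\gamma W(\gamma),
\]
with $W=Q$ if there is no crossing. We let $\Lambda$ be the arc of $\partial Q$ that runs clockwise from the beginning of $A$ to the end of $A'$.
\end{defin}

Note that $A\cup A'\subset\Lambda$ and $\partial W(\gamma)\subset\gamma\cup\Lambda$.

\begin{lem}\label{leftmost}
\begin{enumerate}
\item[(i)] If a crossing exists, there are crossings $\gamma_n$ such that $W(\gamma_n)$ decreases to $W$. In particular, a compact set that misses $W$ misses some $W(\gamma)$.
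\item[(ii)] If $\omega'$ agrees with $\omega$ on $W(\omega)$, then $W(\omega')=W(\omega)$, and $\omega'$ has a crossing if and only if $\omega$ has one.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Apply Lemma~\ref{union} to the closed right sides of two crossings $\gamma,\gamma'$. The boundary of the filled union consists of an arc of $\partial Q$ and a crossing $\gamma''\subset\gamma\cup\gamma'$, and $W(\gamma'')\subset W(\gamma)\cap W(\gamma')$. Since $W$ is already the intersection of countably many $W(\gamma)$, the claim follows.

(ii) This is clear if $\omega$ has no crossing. Otherwise, by local finiteness, the two configurations agree on a neighbourhood of $W(\omega)$. For large $n$, $\gamma_n$ is then a crossing for $\omega'$, so $W(\omega')\subset W(\omega)$. We may now exchange the roles of $\omega$ and $\omega'$.
\end{proof}

For constant pressure $P\equiv p>0$ we use the following \emph{touching principle}. Suppose that a disc of radius larger than $1/p$ touches a barrier at a point $x$, not an endpoint, and lies on its left near $x$. Then $\Theta>\pi$ at $x$, and so $x$ is a grain. Indeed, otherwise $\Theta=\pi$ and the barrier is tangent to the disc, which it enters because $H\ge p$. Applied to a supporting line, the principle shows that every pocket has a grain on its boundary.

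\begin{lem}\label{small}
Let $P\equiv1$.
\begin{enumerate}
\item[(i)] A barrier whose endpoints are at distance at least $5$ contains a grain.
\item[(ii)] There are disjoint discs $b_1,\dots,b_m$ of equal area, depending only on $\vartheta$, with the following property. Given one grain in each of them, there is a pocket $T$ whose boundary passes through these grains, with $D_{3/2}\subset T\subset D_3$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) After a rotation, a sub-arc crosses a vertical strip of width $5$ from left to right. Lower a disc of radius $2$ along the middle of the strip until it touches this sub-arc, and apply the touching principle.

(ii) Take very small discs about the vertices of a regular $m$-gon inscribed in $\partial D_2$. Join consecutive grains clockwise by short arcs of curvature $1$. If $m$ is large, all the angles $\Theta$ are smaller than $\pi+2\vartheta$.
\end{proof}

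The next lemma links barriers to the capillary equation. It is proved in Appendix~\ref{app}.

\begin{lem}\label{equilibrium}
Let $P\equiv p>0$. Every pocket $T$ is contained in a pocket $T'\subset\conv T$ whose boundary is an equilibrium interface.
\end{lem}

We finish with two facts about arbitrary arcs. Rigid motions always preserve orientation, and we fix $\varepsilon=1/400$.

\begin{lem}[Ramps]\label{ramp}
Every simple arc of diameter at least $\Delta$ has a sub-arc of diameter at most $\Delta$ that, after a rigid motion, starts at the origin, lies in $\{x_2\le0\}$, and ends at a point with modulus at least $\varepsilon\Delta/16$ and argument in $[-\varepsilon,0]$.
\end{lem}

\begin{proof}
Pass to a sub-arc of diameter exactly $\Delta$ whose endpoints realise the diameter. Place its start at $a=(0,0)$ and its end at $b=(\Delta,0)$. It lies in $[0,\Delta]\times[-\Delta,\Delta]$ and meets the vertical sides only at $a$ and $b$.

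Let $q(s)$ be a point of the arc that maximises $x_2-sx_1$. Comparison with $a$ and $b$ gives $q_1(4)\le\Delta/4$ and $q_1(-4)\ge3\Delta/4$. Dividing $[-4,4]$ into steps of length $\varepsilon$, we find $s$ such that $q=q(s)$ and $q'=q(s-\varepsilon)$ satisfy $q_1'-q_1\ge\varepsilon\Delta/16$. The arc lies below the line of slope $s$ through $q$. By maximality, the segment from $q$ to $q'$ has slope in $[s-\varepsilon,s]$.

It remains to see that $q$ comes before $q'$. The upward vertical rays from $q$ and $q'$ do not meet the arc again. If $q'$ came first, the part of the arc from $a$ to $q'$ with the ray from $q'$ would be disjoint from the part from $q$ to $b$ with the ray from $q$. This is impossible in the strip $0\le x_1\le\Delta$, because $q_1<q_1'$.
\end{proof}

\begin{lem}\label{minkowski}
Let $\gamma,\sigma:[0,1]\to\R^2$ be continuous, with displacements $e=\gamma(1)-\gamma(0)$ and $e'=\sigma(1)-\sigma(0)$. The set of $v$ for which $\sigma+v$ meets $\gamma$ has area at least $|\det(e,e')|$.
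\end{lem}

\begin{proof}
Assume $\det(e,e')\neq0$. The map $(s,s')\mapsto\gamma(s)-\sigma(s')$ induces a map of degree $\pm1$ from $\R^2/\Z^2$ to $\R^2/(\Z e+\Z e')$. Such a map is onto.
\end{proof}

\section{The Probabilistic Analysis}\label{sec:prob}

Until Section~\ref{sec:gravity} the pressure is constant. We use three probabilities:
\begin{itemize}
\item $u(L)$, that some barrier joins $\partial D_L$ and $\partial D_{2L}$, in either direction;
\item $t(L)$, that some pocket $T$ satisfies $D_L\subset T\subset D_{2L}$;
\item $f(l_1,l_2)$, that some barrier in $[0,l_1]\times[0,l_2]$ goes from the left side to the right side.
\end{itemize}
These events are increasing in $\omega$. The first two depend only on the grains in the annulus, and the third only on those in the rectangle. They are projections of Borel sets, hence measurable for the completed law. The law is invariant under rigid motions. Constants $c,C>0$ depend only on $\vartheta$ unless we say otherwise.

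We use the standard tools for Poisson processes \cite{LP}. By the Harris inequality, increasing events are positively correlated, and so are decreasing events. This gives the square-root trick: if a union of $n$ increasing events has probability at least $1-\delta$, then one of them has probability at least $1-\delta^{1/n}$. Also, computing the Hellinger distance shows that for an event $\mathcal A$ determined by the grains in $D_r$,
\begin{equation}\label{tv}
|\Prob_\nu(\mathcal A)-\Prob_{\nu'}(\mathcal A)|\le \sqrt\pi\, r\,|\sqrt\nu-\sqrt{\nu'}|.
\end{equation}

Let $\ell\le L/5$. Covering $\partial D_L$ by $n\le CL/\ell$ discs of radius $\ell$, we get
\begin{equation}\label{cover}
u(L)\le n\,u(\ell),\qquad (1-u(\ell))^n\le1-u(L).
\end{equation}
Placing disjoint annuli along the midline of a rectangle, we get
\begin{equation}\label{strip}
f(l_1,l_2)\le u(l_2)^{\lfloor l_1/(4l_2)\rfloor}.
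\end{equation}

A $*$-path in $\Z^2$ is a sequence of distinct sites in which consecutive sites are at sup-distance $1$.

\begin{lem}\label{peierls}
There is an absolute constant $\delta_0\in(0,1/2)$ with the following property. Suppose that each site of $\Z^2$ is bad with probability at most $\delta_0$, and that sites at mutual sup-distance at least $5$ are independent. Then the probability that some $*$-path of $n$ sites from the origin has at least $n/2$ bad sites is at most $e^{-n}$.
\end{lem}

\begin{proof}
There are at most $8^n$ paths and $2^n$ subsets of each. A subset of size at least $n/2$ contains $n/50$ independent sites. Choose $\delta_0$ with $16\,\delta_0^{1/50}\le e^{-1}$.
\end{proof}

A dilation by the factor $p>0$ turns pressure $p$ and intensity $1$ into pressure $1$ and intensity $\nu=p^{-2}$. In the proofs it is convenient to fix $P\equiv1$ and vary $\nu$. By Lemma~\ref{small}(i), we can choose $\nu_->0$ such that $u(5)\le\delta_0$ at intensity $\nu_-$.

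\subsection{Crossing estimates at a fixed scale}

In this subsection $P\equiv1$, and all constants are uniform in $\nu\ge\nu_-$. We begin with the estimate that produces right turns.

\begin{lem}[Gluing]\label{gluing}
In the setting of Definition~\ref{def:crossing}, let $\mathcal C$ be the event that a crossing exists. Let $V$ be compact and $Z$ closed, with
\[
\dist(V,\Lambda)>6,\qquad\dist(Z,Q)>6,
\]
and let $V^+=\{x:\dist(x,V)\le6\}$. For a fixed compact set $K\subset Q$, let $\phi(K)$ be the probability that some barrier in $V$ meets $K$ and ends in $Z$. Let $\mathcal E$ be the event that some barrier in $U\cup V^+$ goes from $A$ to $Z$. Then
\[
\Prob(\mathcal E)\ge c\,\E\big[\phi(W)\mathbf 1_{\mathcal C}\big],
\]
where $c$ does not depend on the sets involved.
\end{lem}

\begin{proof}
\emph{Step 1: conditioning on $W$.} By Lemma~\ref{leftmost}(ii), a finite set $Y\subset\omega$ equals $\omega\cap W(\omega)$ if and only if $Y\subset W(Y)$ and $\omega\setminus Y$ misses $W(Y)$. In that case $Y$ determines $W$ and $\mathcal C$. The multivariate Mecke formula then shows that, given $\omega\cap W$, the remaining grains form a Poisson process outside $W$. The event that defines $\phi(K)$ depends only on the grains outside $K$, since we may start the barrier at its last visit to $K$. Hence
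\[
\E[\phi(W)\mathbf 1_{\mathcal C}]=\Prob(\mathcal F),
\]
where $\mathcal F$ is the event that $\mathcal C$ occurs and some barrier $\sigma\subset V$ starts in $W$, has no other point in $W$, and ends in $Z$. It suffices to prove that $\Prob(\mathcal F\setminus\mathcal E)\le C\Prob(\mathcal E)$.

\emph{Step 2: inserting a pocket.} For $z\in\Z^2$ and $I\subset\{1,\dots,m\}$, let $\mathcal F_{z,I}$ be the event that $\mathcal F\setminus\mathcal E$ occurs with some $\sigma$ starting in $D_1(z)$, and that $z+b_i$ is free of grains exactly for $i\in I$. These events cover $\mathcal F\setminus\mathcal E$. Call $(z,I)$ \emph{marked} in $\omega$ if each $z+b_i$ with $i\in I$ contains exactly one grain, and deleting these grains gives a configuration in $\mathcal F_{z,I}$. Then
\[
\Prob\big((z,I)\mbox{ is marked}\big)=(\nu|b_1|)^{|I|}\,\Prob(\mathcal F_{z,I})\ge c\,\Prob(\mathcal F_{z,I}).
\]
We show that a configuration with a marked pair belongs to $\mathcal E$, and that it cannot have two marked pairs with $|z_1-z_2|>6$. The number of marked pairs is then at most $C\mathbf 1_{\mathcal E}$, and taking expectations finishes the proof.

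\emph{Step 3: one marked pair.} Let $(z_1,I_1)$ be marked in $\omega$, and let $\omega_1\notin\mathcal E$ be the configuration after deletion. Let $\sigma_1$ be the corresponding barrier of $\omega_1$. By Lemma~\ref{small}(ii), $\omega$ has a pocket $T_1$ with $D_{3/2}(z_1)\subset T_1\subset D_3(z_1)$ that contains the deleted grains. It contains the start of $\sigma_1$, which lies in $V\cap W(\omega_1)$. Therefore
\begin{equation}\label{far}
T_1\subset V^+,\qquad T_1\cap(\Lambda\cup Z)=\emptyset .
\end{equation}
Let $\tau_1$ be the part of $\sigma_1$ from its last visit to $T_1$ onwards. It misses $W(\omega_1)$, and hence also the smaller set $W(\omega)$.

The pocket $T_1$ meets $W(\omega)$. Otherwise some crossing $\gamma$ of $\omega$ would have $W(\gamma)\cap T_1=\emptyset$. This $\gamma$ would be a crossing of $\omega_1$, contradicting $T_1\cap W(\omega_1)\ne\emptyset$.

We now record a construction.

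\smallskip
\noindent$(*)$ \emph{Let $\eta\in\mathcal C$ be a configuration, and let $T$ be a pocket of $\eta$ that satisfies \eqref{far} and meets $W(\eta)$. Let $\tau\subset V$ be a barrier of $\eta$ from $T$ to $Z$ that meets $T$ only at its start and misses $W(\eta)$. Then $\eta\in\mathcal E$.}
\smallskip

Indeed, choose a crossing $\gamma$ with $W(\gamma)\cap\tau=\emptyset$. The connected set $T$ meets both $W(\gamma)$ and its complement, and it avoids $\Lambda$. So it meets $\gamma$. Stop $\gamma$ at its first visit to $T$ and apply Lemma~\ref{junction}.

Applying $(*)$ to $\omega$, $T_1$ and $\tau_1$, we obtain $\omega\in\mathcal E$.

\emph{Step 4: two marked pairs.} Suppose that $(z_2,I_2)$ is also marked, with $|z_1-z_2|>6$, and define $\omega_2,T_2,\tau_2$ in the same way. Then $T_1\cap T_2=\emptyset$, so $T_2$ is a pocket of $\omega_1$. It meets $W(\omega)\subset W(\omega_1)$. If $\tau_1$ met $T_2$, we could apply $(*)$ to $\omega_1$, $T_2$ and the part of $\tau_1$ after its last visit to $T_2$. This would give $\omega_1\in\mathcal E$, which is false. Hence $\tau_1\cap T_2=\emptyset$, and likewise $\tau_2\cap T_1=\emptyset$.

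Take a crossing $\gamma$ of $\omega$ such that $W(\gamma)$ misses $\tau_1\cup\tau_2$. As above, $\gamma$ meets both pockets. Say that it meets $T_1$ first. The barrier that Lemma~\ref{junction} builds from $\gamma$, $T_1$ and $\tau_1$ then avoids $T_2$. It is therefore a barrier of $\omega_2$, and $\omega_2\in\mathcal E$. This is a contradiction.
\end{proof}

Next we obtain barriers in thin rectangles from barriers of uncontrolled shape. We do so by pushing the endpoint of a crossing along the top side of a long rectangle.

\begin{lem}\label{thin}
Let $d=\varepsilon^2L/640$. For every $\delta>0$ there is $c_\delta>0$ such that, if $L$ exceeds an absolute constant and $u(L)\ge\delta$, then
\[
\max\{f(20d,d),\,f(20L,L)\}\ge c_\delta .
\]
\end{lem}

\begin{proof}
Let $k_0=\lceil25L/d\rceil$, which is an absolute constant, and let $X=(k_0+10)L$. For $0\le k\le k_0$ we use Definition~\ref{def:crossing} with
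\[
Q_k=[-X,X]\times[-L/2,7k],\quad A=[-2L,2L]\times\{-L/2\},\quad A_k'=[y_k,y_k+d]\times\{7k\},
\]
and $U=\operatorname{int}Q_k\cup A\cup A'_k$. Let $a_k$ be the probability of a crossing. We choose the numbers $y_k$ inductively.

A barrier that crosses the annulus has a sub-arc in $[-2L,2L]^2$ whose endpoints are at distance at least $L$. After one of four rotations, this sub-arc crosses one of twenty horizontal strips of height $L/2$ upwards. By a union bound, we can choose $y_0\in[-2L,2L]$ with $a_0\ge c\delta$. We claim that, given $y_k$, there is $y_{k+1}\in[y_k+d,y_k+L]$ with
\begin{equation}\label{recursion}
a_{k+1}\ge c\delta\,\big(a_k-2f(20d,d)\big).
\end{equation}
This proves the lemma. Indeed, we may assume $c\delta\le1$, so that $a_{k_0}\ge(c\delta)^{k_0+1}-2k_0f(20d,d)$. On the other hand $y_{k_0}\ge23L$, and $Q_{k_0}$ has height at most $L$. Hence $a_{k_0}\le f(20L,L)$.

To prove \eqref{recursion}, translate so that $A_k'=[0,d]\times\{0\}$. Set
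\[
V=\overline{D_{L/5}}\cap\big(\{x_2\le-d/2\}\cup\{x_1\ge2d\}\big),\qquad Z=\{x_2=7\}.
\]
Here $\Lambda$ consists of part of the bottom side, the left side, and the top side up to $x_1=d$. So Lemma~\ref{gluing} applies when $L$ is large.

Let $\mathcal G$ be the event that $\mathcal C$ occurs, that no barrier crosses $[-20d,0]\times[-d,0]$ from left to right, and that none crosses $[d,21d]\times[-d,0]$ from right to left. Then $\Prob(\mathcal G)\ge a_k-2f(20d,d)$. We show that
\begin{equation}\label{phi}
\phi(W)\ge c\delta\quad\mbox{on }\mathcal G .
\end{equation}

Fix $\omega\in\mathcal G$ and a crossing $\gamma$. The last entrance of $\gamma$ into $[-20d,21d]\times[-d,0]$ must be at a point $q$ of the bottom side of this box. Let $\gamma^*$ be the sub-arc of $\gamma$ that starts at $q$ and stops on first reaching distance $d/10$ from $q$.

Let $\omega'$ be a second configuration, in which the annulus $\overline{D_{2L}}\setminus D_L$ is crossed. By Lemma~\ref{ramp} with $\Delta=L/10$, it has a barrier $\sigma\subset\overline{D_{2L}}$ that is a ramp. The endpoints of $\sigma$ are at distance at least $\varepsilon\Delta/16=4d/\varepsilon$. Let $\sigma^*$ be its initial piece, stopped at distance $d/10$ from the start. Let $g$ be a uniform rotation about the origin, followed by an independent uniform translation in $D_{3L}$. Call $g$ \emph{favourable} if
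\begin{itemize}
\item its rotation puts $\sigma$ in the position of Lemma~\ref{ramp}, turned anticlockwise by a further angle $\theta\in[2\varepsilon,3\varepsilon]$, up to a translation; and
\item $g\sigma^*$ meets $\gamma^*$.
\end{itemize}
All the translations that give the second property lie in $D_{3L}$. By Lemma~\ref{minkowski}, for some $\theta_0$ the probability that $g$ is favourable is at least
\[
\frac{1}{18\pi^2L^2}\int_{2\varepsilon}^{3\varepsilon}\Big(\frac d{10}\Big)^2|\sin(\theta+\theta_0)|\,d\theta\ \ge\ c .
\]

Let $g$ be favourable, and let $z$ be the start of $g\sigma$. Then $|z-q|\le d/5$, so $-1.2d\le z_2\le-0.8d$ and $z_1\ge-21d$. Moreover
\[
g\sigma\subset\{x_2\le z_2+4\varepsilon\max(x_1-z_1,0)\}.
\]
A point of $g\sigma$ with $x_1\le2d$ therefore has $x_2\le-0.8d+0.23d<-d/2$. Since $g\sigma$ has diameter at most $L/10$, it lies in $V$. Its endpoint has height at least $z_2+(4d/\varepsilon)\sin\varepsilon>7$, so it reaches $Z$. It meets $\gamma^*$ before doing so.

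Thus, with probability at least $c$ over $g$, the barrier $g\sigma$ lies in $V$, reaches $Z$, and meets $W(\gamma)$ no later than its first visit to $Z$. Apply this to the crossings $\gamma_n$ of Lemma~\ref{leftmost}(i). The corresponding sets of motions decrease, so by compactness the same holds with $W$ in place of $W(\gamma)$. If $\omega'$ is Poisson and independent of $g$, then $g\omega'$ is Poisson. Fubini's theorem gives $\phi(W)\ge c\,u(L)$, which is \eqref{phi}.

By Lemma~\ref{gluing}, $\Prob(\mathcal E)\ge c\delta\,\Prob(\mathcal G)$. On $\mathcal E$, stop the barrier at its first visit to $Z$, and restart it at its last previous visit to $A$. The result meets $\partial Q_{k+1}$ only at its endpoints. It ends in $V^+\cap Z\subset[d,L]\times\{7\}$. Covering this segment by a bounded number of segments of length $d$ gives \eqref{recursion}.
\end{proof}

\begin{lem}\label{star}
Let $\ell\ge7$. With probability at least $c\,f(20\ell,\ell)^{48}$ there is a pocket $T$ with $D_{21\ell}\subset T\subset D_{30\ell}$.
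\end{lem}

\begin{proof}
We measure lengths in units of $\ell$. Apply Lemma~\ref{gluing} with
\[
Q=[0,20]\times[17,21],\quad U=[0,20]\times[18,19],\quad V=[18,19]\times[0,20],\quad Z=\{x_2=0\},
\]
where $A$ and $A'$ are the left and right sides of $Q$. The top side of $V$ lies in $W$. Hence both $\Prob(\mathcal C)$ and $\phi(W)$ are at least $f(20\ell,\ell)$, and $\Prob(\mathcal E)\ge cf(20\ell,\ell)^2$.

On $\mathcal E$, some barrier in $U\cup V^+$ runs from the vertical axis to the horizontal axis through the open first quadrant. Together with two segments of the axes, it bounds a region $K\subset D_{30}$. The boundary points of $K$ that are not good lie in $\overline{D_{20}}$. The interior of $K$ contains $(0,17)^2$, and therefore contains the arc of $\partial D_{21}$ between the angles $37^\circ$ and $53^\circ$.

By the Harris inequality, the $24$ rotations of $\mathcal E$ by multiples of $15^\circ$ all occur with probability at least $\Prob(\mathcal E)^{24}$. The interiors of the corresponding regions then cover $\partial D_{21}$. The boundary of their filled union lies outside $D_{21}$, so by Lemma~\ref{union} it consists of good points.
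\end{proof}

\begin{prop}[Russo--Seymour--Welsh estimate]\label{rsw}
There is $L_0$ such that for every $\delta>0$ there is $c(\delta)>0$ with the following property: if $L\ge L_0$ and $u(L)\ge\delta$, then $t(L)\ge c(\delta)$.
\end{prop}

\begin{proof}
By \eqref{cover}, $u(L/100)\ge c\delta$. Lemmas~\ref{thin} and \ref{star} give a scale $\ell\in[cL,L/100]$ at which the pocket of Lemma~\ref{star} has probability bounded below in terms of $\delta$. Cover $\partial D_{3L/2}$ by a bounded number of discs of radius $21\ell$ centred on it. Now use the Harris inequality and Lemma~\ref{union}.
\end{proof}

The last two lemmas of this subsection say what happens when $u$ comes close to $0$ or to $1$.

\begin{lem}\label{finite}
Let $\ell\ge1$.
\begin{enumerate}
\item[(i)] If $u(\ell)\le\delta_0$, the probability that a barrier of diameter at least $n$ meets $D_\ell$ is at most $Ce^{-cn/\ell}$. In particular $u(L)\to0$ as $L\to\infty$.
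\item[(ii)] If $t(\ell)\ge1-\delta_0$, then $t(n)\ge1-Ce^{-cn/\ell}$ and $f(l_1,l_2)\ge1-C(1+l_1)e^{-cl_2/\ell}$. In particular $u(L)\to1$ as $L\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Tile the plane by squares of side $\ell$ centred at the sites $z\in\ell\Z^2$. The square of $z$ lies in $D_\ell(z)$.

For (i), call $z$ bad if the translate to $z$ of the event in $u(\ell)$ occurs. Every square met by a barrier of diameter larger than $4\ell$ is bad. Now apply Lemma~\ref{peierls}.

For (ii), call $z$ bad if the translate of the event in $t(\ell)$ fails. The bounds are trivial unless $n/\ell$ or $l_2/\ell$ is large. By Lemma~\ref{peierls} and planar duality, outside an event of the stated probability there is a nearest-neighbour circuit of good sites around the origin in $D_{8n/5}\setminus D_{7n/5}$. The filled union of their pockets is the required pocket. In the same way, there is a path of good sites along the middle third of the strip $\R\times[0,l_2]$ that passes beyond both ends of the rectangle. The resulting pocket lies in the strip, and its boundary has a sub-arc that crosses the rectangle from left to right. Finally, $u(L)\ge f(2L,L/2)$.
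\end{proof}

\begin{lem}\label{high}
There are $\delta\in(0,\delta_0]$ and $L_1\ge L_0$ such that, if $L\ge L_1$ and $u(L)\ge1-\delta$, then $t(L')\ge1-\delta_0$ for some $L'\in[L,800L]$.
\end{lem}

\begin{proof}
Let $N=1000$. We first choose a small $\eta>0$, then $\delta$, and we put $L_1=L_0/\eta$. If $\delta$ is small in terms of $\eta$, then \eqref{cover} gives $u(\ell)\ge1/2$ for $2\eta L\le\ell\le L/5$. By Proposition~\ref{rsw} and independence across dyadic scales, we can choose $\eta$ so that
\begin{equation}\label{patch}
\Prob\big(\mbox{some pocket $T$ satisfies } D_{2\eta L}\subset T\subset D_{L/2}\big)\ge1-\frac{\delta_0}{6N}.
\end{equation}
Below, ``almost certain'' means that the probability tends to $1$ as $\delta\to0$, uniformly in $L$ and $\nu$.

By the square-root trick there are points $a,b$ with $L/2\le|a-b|\le5L$ such that it is almost certain that a barrier in $D_{5L}(a)$ goes from $D_{\eta L}(a)$ to $D_{\eta L}(b)$. Take a regular $N$-gon of side $|a-b|$ centred at the origin. Its circumradius $\rho$ lies in $[79L,800L]$. Place rigid copies of this event clockwise along its sides. It is almost certain that they all occur. Joining consecutive barriers by segments inside the small discs, we obtain a closed path with $2N$ simple pieces. It lies in $D_{\rho+5L}\setminus D_{\rho-5L}$ and has winding number $-1$ about the origin.

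Consider the closed paths with negative winding number that consist of at most $2N$ sub-arcs of these pieces, each run forwards between vertices of the plane graph that they form. A shortest such path is simple. Indeed, a double point would lie on two different sub-arcs and would split the path into two shorter closed paths. Each would have at most $2N$ sub-arcs, and one would have negative winding number.

We have thus found a region $K$ with $D_{\rho-5L}\subset K\subset D_{\rho+5L}$ whose boundary points are good except on the $N$ segments and at the $2N$ or fewer junctions. The exceptional points are covered by $3N$ discs $D_{2\eta L}(z_i)$ with $z_i\in\eta L\Z^2\cap D_{\rho+6L}$. For a given list $(z_i)$, the existence of such a region is an increasing event, and the number of lists is bounded in terms of $\eta$. By the square-root trick, for some deterministic list this event has probability at least $1-\delta_0/2$, provided $\delta$ is small.

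By \eqref{patch}, with probability at least $1-\delta_0/2$ each of these $3N$ discs lies in a pocket contained in $D_{L/2}(z_i)$. Take the filled union of $K$ and of the pockets whose discs meet $\partial K$. By Lemma~\ref{union} it is a pocket. It contains $D_{\rho-5L}$ and lies in $D_{\rho+7L}$, so $L'=\rho-5L$ works.
\end{proof}

\subsection{The regime $B=0$ and $p=p_c$}\label{sec:critical}

We first define the critical pressure. Keep $P\equiv1$, and take $\delta$ and $L_1$ from Lemma~\ref{high}. Let $J_-$ be the set of $\nu\ge\nu_-$ for which $u(L)<\delta$ for some $L\ge L_1$. Let $J_+$ be the set of those for which $u(L)>1-\delta$ for some $L\ge L_1$. Both sets are relatively open by \eqref{tv}. They are disjoint, because $u(L)\to0$ on $J_-$ and $u(L)\to1$ on $J_+$, by Lemmas~\ref{finite} and \ref{high}. We have $\nu_-\in J_-$. By Lemma~\ref{small}(ii), $t(3/2)\to1$ as $\nu\to\infty$, so all large $\nu$ belong to $J_+$. By connectedness, some $\nu_c>\nu_-$ belongs to neither set, that is,
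\begin{equation}\label{nuc}
\delta\le u(L)\le1-\delta\qquad\mbox{for all } L\ge L_1\mbox{ at intensity }\nu_c .
\end{equation}
We set $p_c=\nu_c^{-1/2}$. Theorem~\ref{thm:off} will show that $\nu_c$ is unique. In the statements that follow, the intensity is again $1$ and the pressure is $p$.

\begin{thm}\label{thm:critical}
For every $\vartheta\in(0,\pi)$ there are positive constants $c_0,c,C,\kappa,L_2$ such that the following hold.
\begin{enumerate}
\item[(i)] If $L\ge L_2$ and $|p-p_c|\le c_0/L$, then $t(L)\ge c$ and $u(L)\le1-c$.
\item[(ii)] Let $p=p_c$. For every $\rho>0$ there is $c_\rho>0$ such that, for all large $L$,
\[
c_\rho\le f(\rho L,L)\le1-c_\rho .
\]
\item[(iii)] Let $p=p_c$. With probability at least $1-Ce^{-c\sqrt L}$, every barrier of diameter at least $L$ that meets $D_L$ has length at least $cL^{1+\kappa}$.
\end{enumerate}
The same statements hold with equilibrium interfaces in place of barriers.
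\end{thm}

\begin{proof}
Part (i) follows from \eqref{nuc}, Proposition~\ref{rsw} and \eqref{tv}, after dilating by $p$.

For the lower bound in (ii), cover the midline of the rectangle by boundedly many discs of radius $L/5$ centred on it. By (i), the Harris inequality and Lemma~\ref{union}, with probability bounded below there is a pocket in $\R\times[0,L]$ that extends beyond both ends of the rectangle. By Lemma~\ref{equilibrium} we may take its boundary to be an equilibrium interface, and a sub-arc of this boundary crosses the rectangle. For the upper bound, cover the left side by boundedly many discs of radius $\min(\rho,1)L/5$. By (i) and the Harris inequality, with probability bounded below none of the corresponding annuli is crossed.

We turn to (iii). Let $K$ be a large integer and $r_k=K^kL_2$. Call a point $x$ \emph{$k$-fast} if some barrier of length less than $(K+1)^kL_2$ starts at $x$, stays in $\overline{D_{r_k}(x)}$ and ends on its boundary. Let $q_k$ be the probability that $D_{r_k}$ contains a $k$-fast point. Then $q_0=0$. We claim that
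\begin{equation}\label{fast}
q_{k+1}\le CK^4\big(q_k^2+e^{-c\sqrt K}\big).
\end{equation}

By independence, the probability that $D_{2r_{k+1}}$ contains two $k$-fast points at distance more than $8r_k$ is at most $CK^4q_k^2$. Suppose that it does not, so that its $k$-fast points all lie in one open disc of radius $9r_k$. Let $\gamma$ be a barrier witnessing a $(k+1)$-fast point of $D_{r_{k+1}}$. Delete the part of $\gamma$ between its first and last visits to the closure of that disc. At most two arcs remain. If the distances between their endpoints are $s_1r_k$ and $s_2r_k$, then $s_1+s_2\ge K-18$.

Cut each arc successively at the first point at distance $r_k$ from the previous cut. This gives $n_j\ge s_j-1$ complete pieces and one remainder. Every complete piece has length at least $(K+1)^kL_2$, so $n_1+n_2\le K$. Hence $n_j\le s_j+19$. Take the arc with the larger $s_j$, so that $K/2-9\le s_j\le K+1$. For each of its points, the distances to its two endpoints add up to at most $(s_j+22)r_k$. The arc therefore stays within $C\sqrt K\,r_k$ of the line through its endpoints. Rounding the endpoints to $r_k\Z^2$, we see that it crosses lengthwise one of $CK^4$ fixed rectangles of length $Kr_k/3$ and width $C\sqrt K\,r_k$. Now \eqref{strip} and (i) give \eqref{fast}.

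Fix $K$ so large that \eqref{fast} gives, by induction, $q_k\le2CK^4e^{-c\sqrt K}\le\delta_0$ for all $k$. Choose $k$ with $r_k\le\sqrt L<r_{k+1}$. Call a square of side $r_k$ bad if it contains a $k$-fast point. By Lemma~\ref{peierls}, outside an event of probability $Ce^{-c\sqrt L}$, every barrier as in (iii) meets at least $cL/r_k$ squares that are not bad and are at mutual distance at least $4r_k$. From a point in each of them, follow the barrier until it has moved a distance $r_k$. This is possible with at most one exception. The resulting sub-arcs are disjoint, and each has length at least $(K+1)^kL_2$. The total length is at least $cL(1+1/K)^k\ge cL^{1+\kappa}$.

Finally, the upper bounds and (iii) pass to equilibrium interfaces because these are barriers. The lower bound on $t$ passes to them by Lemma~\ref{equilibrium}.
\end{proof}

\subsection{The regime $B=0$ and $p\neq p_c$}\label{sec:off}

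\begin{thm}\label{thm:off}
There is $\beta>0$ such that, with $\xi=1+|p-p_c|^{-\beta}$, the following hold.
\begin{enumerate}
\item[(i)] If $p>p_c$, the probability that a barrier of diameter at least $n$ meets $D_1$ is at most $Ce^{-cn/\xi}$.
\item[(ii)] If $p<p_c$, then $t(n)\ge1-Ce^{-cn/\xi}$ and $f(l_1,l_2)\ge1-C(1+l_1)e^{-cl_2/\xi}$.
\end{enumerate}
\end{thm}

\begin{proof}
By monotonicity in $p$ we may assume that $p$ is close to $p_c$. Normalise to $P\equiv1$, with $\nu\in[\nu_-,2\nu_c]$. Suppose that for some $L\ge L_1$,
\begin{equation}\label{window}
\delta\le u(\ell)\le1-\delta\qquad\mbox{for all }\ell\in[L_1,L].
\end{equation}
We show that $|\nu-\nu_c|\le CL^{-\alpha}$ for some $\alpha\in(0,1)$. By \eqref{nuc} and monotonicity, \eqref{window} holds at every intensity between $\nu$ and $\nu_c$. At these intensities, independence across dyadic annuli shows that a barrier joins a unit square to distance $s\in[1,2L]$, in either direction, with probability at most $Cs^{-\alpha}$.

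Let $F$ be the indicator of the event in $u(L)$. We regard it as a function of the independent configurations in the closed unit squares that meet the annulus. The inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}, in the form for product spaces used in \cite{DRT}, states that
\[
\operatorname{Var}F\le\sum_i\delta_i\,\Prob(F\ne F^{(i)}).
\]
Here $F^{(i)}$ is obtained by resampling square $i$, and $\delta_i$ is the probability that square $i$ is revealed by a given algorithm that determines $F$.

Choose a radius uniformly in $[L,2L]$, and reveal the squares that meet the circle of that radius. Then keep revealing any square met by a barrier that starts or ends on the circle and lies both in the annulus and in the revealed squares. When this stops, every barrier in the annulus that starts or ends on the circle lies in revealed squares. Since every crossing of the annulus meets the circle, $F$ is determined. A revealed square meets the circle or is joined to it by a barrier. Averaging over the radius gives $\delta_i\le CL^{-\alpha}$.

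Put $\nabla_xF=F(\omega\cup\{x\})-F(\omega)\in\{0,1\}$. The Poincar\'e inequality in each square and the Russo formula for Poisson processes \cite[Chapters 18 and 19]{LP} give
\[
\sum_i\Prob(F\ne F^{(i)})\le2\nu\int\E\nabla_xF\,dx=2\nu\,\frac{d}{d\nu}u(L).
\]
Since $\operatorname{Var}F\ge\delta(1-\delta)$, we get $\frac d{d\nu}u(L)\ge cL^\alpha$ between $\nu$ and $\nu_c$. Integration gives $|\nu-\nu_c|\le CL^{-\alpha}$.

So if $\nu\ne\nu_c$, there is a scale $\ell\in[L_1,C|\nu-\nu_c|^{-1/\alpha}]$ with $u(\ell)\notin[\delta,1-\delta]$. By \eqref{nuc} and monotonicity, $u(\ell)<\delta$ if $\nu<\nu_c$, and $u(\ell)>1-\delta$ if $\nu>\nu_c$. Lemmas~\ref{finite} and \ref{high} give the theorem with $\beta=1/\alpha$.
\end{proof}

We can now exclude a compact phase. Let $S_n(p)$ be the probability that the origin lies in no pocket contained in $D_n$. Then $S_n(p)$ decreases to $S(p)$ as $n\to\infty$.

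\begin{thm}\label{thm:sat}
For every $\vartheta\in(0,\pi)$, the saturation $S$ is continuous and non-decreasing on $\R$, and $S(p)=0$ for $p\le p_c$. There are $\alpha,\beta'>0$ such that
\[
cn^{-\beta'}\le S_n(p_c)\le Cn^{-\alpha}\qquad(n\ge1),
\]
\[
c(p-p_c)^{\beta'}\le S(p)\le C(p-p_c)^{\alpha}\qquad(p_c<p<p_c+1).
\]
\end{thm}

\begin{proof}
If $|p-p_c|\le c_0/n$, then Theorem~\ref{thm:critical}(i) and independence across dyadic annuli give $S_n(p)\le Cn^{-\alpha}$. Hence $S(p_c)=0$, and $S=0$ below $p_c$ by monotonicity. Taking $n=c_0/(p-p_c)$ gives the upper bound on $S(p)$.

Let $p\ge p_c$. Consider a pocket that contains the origin and has diameter in $[2^j,2^{j+1})$. It lies in $D_{2^{j+1}}$, and its boundary crosses one of a bounded number of annuli of inner radius $2^j/5$. By Theorem~\ref{thm:critical}(i), monotonicity in $p$ and the Harris inequality, for $j\ge j_0$ there is no such pocket with probability at least $c$. Smaller pockets around the origin are absent if $D_{2^{j_0}}$ contains no grain. By the Harris inequality again, with probability at least $cn^{-C}$ no pocket of diameter less than $2n$ contains the origin. This gives the lower bound on $S_n(p_c)$.

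If $p>p_c$, Theorem~\ref{thm:off}(i) gives
\begin{equation}\label{tail}
\Prob(\mbox{the origin lies in a pocket of diameter at least } n)\le C\sum_{2^{j+1}>n}4^je^{-c2^j/\xi}.
\end{equation}
For $n=C\xi^2$ this is at most $1/2$. The Harris inequality gives $S(p)\ge c\,\xi^{-C}$, which is the remaining lower bound.

Finally, normalise to $P\equiv1$. Then each $S_n$ is continuous in $\nu$ by \eqref{tv}. By \eqref{tail}, $S_n\to S$ locally uniformly for $0<\nu<\nu_c$. So $S$ is continuous on $(p_c,\infty)$. Continuity at $p_c$ follows from the upper bound.
\end{proof}

\subsection{The regime $L=O(1/B)$ as $L\to\infty$}\label{sec:gravity}

We now fill the container $Q=[0,L]^2$ from below. We fix $a\ge0$ and take $B=a/L$, so that $P(x)=p-ax_2/L$. A \emph{front} is a crossing of $Q$ from the right wall to the left wall, in the sense of Definition~\ref{def:crossing} with $U=\operatorname{int}Q\cup A\cup A'$. The liquid lies below a front, and the walls are allowed to hold its ends. The set $W$ is the part of the container below all fronts. The \emph{wet set} $\mathcal I$ is $W$ with all pockets contained in $Q$ removed. It increases with $p$, and its discontinuities are the Haines jumps. The extreme heights of the first front that the liquid meets are
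\[
h_-=\inf\{x_2:x\in Q\setminus W\},\qquad h_+=\sup\{x_2:x\in W\}.
\]

\begin{thm}\label{thm:gravity}
Let $\vartheta\in(0,\pi)$ and $a\ge0$, and let $L\to\infty$.
\begin{enumerate}
\item[(i)] For every $p$ and every continuous function $\psi$ on $[0,1]^2$,
\[
\frac1{L^2}\int_{\mathcal I}\psi(x/L)\,dx\longrightarrow\int_{[0,1]^2}\psi(y)\,S(p-ay_2)\,dy\qquad\mbox{in probability.}
\]
\item[(ii)] As $p$ runs through a compact interval, the largest jump of $|\mathcal I|/L^2$ tends to $0$ in probability.
\item[(iii)] Let $a>0$ and $p_c<p<p_c+a$, and put $h=(p-p_c)/B$. There is $\kappa>0$, depending only on $\vartheta$, such that with probability tending to $1$,
\[
|h_\pm-h|\le2B^{-1+\kappa}\qquad\mbox{and}\qquad h_+-h_-\ge cB^{-1/2}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Throughout, we compare with constant pressures. Where $P\le q$, a barrier for the constant pressure $q$ is a barrier for $P$. Where $P\ge q$, the converse holds.

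(i) Fix $y\in(0,1)^2$, and put $x=Ly$ and $q=p-ay_2$. For $\eta>0$ and $n$ fixed, let $Y(x)$ be the indicator that $x$ lies in no pocket for the constant pressure $q+\eta$ contained in $D_n(x)$. For large $L$,
\[
\mathbf 1_{\mathcal I}(x)\le Y(x),\qquad \E Y(x)=S_n(q+\eta).
\]

For a lower bound we may assume that $q-\eta>p_c$, since $S(q)=0$ for $q\le p_c$. If $x\notin\mathcal I$, there are two possibilities. The first is that $x$ lies in a pocket contained in $D_n(x)$, which is then a pocket for the pressure $q-\eta$. The second is that, for some $k\in[0,L]$, a front or the boundary of a larger pocket passes through $x-(0,k)$ and has diameter at least $\max(k,n)$. Within distance $\eta L/(a+1)$ of that point we have $P\ge q-\eta$. By Theorem~\ref{thm:off}(i), the second possibility has probability at most
\[
C\sum_{k\ge0}e^{-c\max(k,n)}+CLe^{-cL},
\]
with constants depending on $q,\eta,a$. Letting $L\to\infty$, then $n\to\infty$, then $\eta\to0$, and using the continuity of $S$, we find that $\Prob(x\in\mathcal I)\to S(q)$. In the same order of limits, $\E|Y(x)-\mathbf 1_{\mathcal I}(x)|\to0$.

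The variables $Y(x)$ and $Y(x')$ are independent when $|x-x'|>2n$. So for $y\ne y'$ the covariance of $\mathbf 1_{\mathcal I}(Ly)$ and $\mathbf 1_{\mathcal I}(Ly')$ tends to $0$. By dominated convergence, the integral in (i) has the stated limiting mean and vanishing variance.

(ii) The function $p\mapsto|\mathcal I|/L^2$ is monotone, and by (i) it converges in probability at each $p$ to a continuous limit. The convergence is therefore uniform on compact intervals, in probability.

(iii) We have $P=p_c-B(x_2-h)$. Let $\beta$ be as in Theorem~\ref{thm:off}, and put $\kappa=1/(2+2\beta)$ and $w=B^{-1+\kappa}$. Where $|x_2-h|\ge w$ we have $|P-p_c|\ge B^\kappa$. At the pressures $p_c\pm B^\kappa$ we have $w/\xi\ge cB^{-1/2}$. By Theorem~\ref{thm:off}, with probability tending to $1$ there is a front in $\{h+w\le x_2\le h+2w\}$, and no barrier in $Q\cap\{x_2\le h-w\}$ has diameter at least $w$. Then no front reaches the height $h-2w$. Hence $h-2w\le h_-\le h_+\le h+2w$.

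For the width, let $s=c_1B^{-1/2}$ with $18c_1^2\le c_0$. Theorem~\ref{thm:critical}(i) then applies at the scales $2s$ and $3s$ for all pressures within $6Bs$ of $p_c$. Consider the levels $y\in h+s\Z$ with $|y-h|\le2w+s$, and the strips $\Sigma_y=\{y\le x_2\le y+2s\}$.

If $y\le h$, then $P\ge p_c-2Bs$ on $\Sigma_y$. By \eqref{strip}, $\Sigma_y$ contains a front with probability at most $e^{-cL/s}$.

If $y>h$, then $P\le p_c+6Bs$ on every disc $D_{6s}((x_1,y))$. There are $cL/s$ disjoint such discs inside $Q$. So, except with probability $e^{-cL/s}$, some pocket in the interior of $Q$ contains a disc $D_{3s}((x_1,y))$. If in addition $\Sigma_y$ contains a front, this pocket overlaps the side of the front that is occupied by air. Lemma~\ref{union} then gives a front that has $(x_1,y-s)$ on its right, and so $h_-\le y-s$.

By a union bound, with probability tending to $1$ none of the exceptional events occurs at any of these levels. Suppose that nevertheless $h_+-h_-<s$, and take the level with $y\le h_-<y+s$. Every front lies in $\{x_2\ge h_-\}$, and by Lemma~\ref{leftmost}(i) some front lies below the height $h_-+s$. This front is contained in $\Sigma_y$. That is impossible both for $y\le h$ and for $y>h$.
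\end{proof}

\begin{rem}
An equilibrium interface that spans the container with the liquid below it is a front. If we exchange the two fluids, it is also a front for the air, with contact angle $\pi-\vartheta$ and pressure $-P$. Assume that the two levels below lie at a macroscopic distance from the top and the bottom of the container. By Theorem~\ref{thm:gravity}(iii), with probability tending to $1$ all such interfaces lie, up to an error $o(1/B)$, in the band
\[
\frac{p-p_c(\vartheta)}B\le x_2\le\frac{p+p_c(\pi-\vartheta)}B .
\]
The advancing liquid stops at the lower edge of this band and the advancing air stops at the upper edge. This is the hysteresis band in the regime studied in \cite[Section 3.4]{CCV}.
\end{rem}

\appendix
\section{Proof of Lemma~\ref{equilibrium}}\label{app}

Call a boundary point of a pocket \emph{reflex} if $\Theta>\pi$ there. Such a point is a grain. Among the pockets that contain $T$ and lie in $\conv T$, choose one with the fewest reflex points, and call it $T$ again.

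A \emph{chord} is a segment $[a,b]$ that joins two reflex points and is otherwise outside $T$. Together with an arc of $\partial T$, it bounds a bounded domain outside $T$, which we call its \emph{bay}. By the touching principle, all points of $T$ on $\partial\conv T$ are reflex. They divide $\partial\conv T$ into chords. The bays of these chords are disjoint, and their arcs partition $\partial T$. We refine this family of chords while keeping these two properties.

Given a chord $[a,b]$, consider the following increasing family of convex \emph{caps} with base $[a,b]$, on the side of the bay. If $|a-b|\le2/p$, the caps are the circular segments, no larger than a half-disc, whose curvature increases from $0$ to $p$. The last one is the \emph{final} cap. If $|a-b|>2/p$, the caps are the circular segments up to the half-disc, followed by the sets swept out as the half-disc moves perpendicularly away from the chord. Except for the final cap, the free boundary of a cap has curvature less than $p$.

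Let $\Gamma$ be the limit of the initial run of closed caps that meet $T$ only at $a$ and $b$. Its interior lies in the bay. Suppose that $\Gamma$ is not the final cap. At $a$ and at $b$, its free boundary is not tangent to the arc of $\partial T$ that bounds the bay. For if it were, that arc, which has $H\ge p$, would enter $\Gamma$ or pass to the wrong side of the chord. Since $\Gamma$ cannot be enlarged without meeting $T$, it must touch $\partial T$ at a point $q\ne a,b$. By the touching principle, $q$ is reflex. The segments $[a,q]$ and $[q,b]$ are chords, because their relative interiors lie in the interior of $\Gamma$ or in earlier caps. We replace $[a,b]$ by these two chords. Their bays are disjoint parts of the old bay, and their arcs partition the old arc.

Each replacement uses a new reflex point, so the process ends. Then, for every chord of the family, the final cap exists and its interior lies in the bay. The free boundaries of these caps are arcs of curvature $p$. They form a simple closed curve, because the bays are disjoint and their arcs on $\partial T$ meet only at endpoints. This curve bounds a region $T'$ with $T\subset T'\subset\conv T$.

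At each vertex, the exterior sector of $T'$ is contained in that of $T$. Hence $T'$ is a pocket. Its vertices are reflex points of $T$, so by minimality they are all reflex for $T'$. Thus $\partial T'$ solves $H=p$, and its corners are grains with $\pi<\Theta\le\pi+2\vartheta$. This gives \eqref{young}. \qed

\end{document}
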